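# The onset of freezing in a lattice solution, and Ising droplet formation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alexander, Biskup and Chayes found a discontinuous freezing transition in an Ising model of a solution of linear size $L$, at solute concentration of order $1/L$. They left open what happens at larger concentrations. We answer this for all concentrations $c_L$ with $Lc_L(1-c_L)\to\infty$, in every dimension $d\ge2$, at every subcritical temperature and in every convex container. We prove a large deviation principle and determine the freezing threshold and the volume and shape of the first crystal. We also prove the droplet formation transition that Biskup, Chayes and Kotecký predicted for the Ising model in dimensions $d\ge3$.

## 1. Introduction

### 1.1 The model

Fix $d\ge2$, $J>J_c(d)$, $\kappa>0$, and a bounded open convex set $\Omega\ni0$. Put $\Lambda=L\Omega\cap\mathbb Z^d$ and $n=|\Lambda|$. Each site carries a spin $\sigma_x=\pm1$ (liquid or ice) and a salt variable $\mathsf S_x\in\{0,1\}$. A configuration has weight
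$$
\exp\Big\{J\sum_{\langle x,y\rangle}\sigma_x\sigma_y+h\sum_x\sigma_x-\kappa\sum_x\mathsf S_x\frac{1-\sigma_x}{2}\Big\},
$$
with $\sigma=+1$ outside $\Lambda$ and with $\sum_x\mathsf S_x$ fixed at the integer value $cn$. Write $M=\sum_{x\in\Lambda}\sigma_x$.

Let $m_*$ be the spontaneous magnetization of the Ising model. Let $\chi=\sum_x\langle\sigma_0;\sigma_x\rangle^+$ be its susceptibility, which is positive and finite (see [16]). For a set $E\subset\mathbb R^d$ of finite perimeter, $\mathcal W(E)$ is the integral of the surface tension over its reduced boundary. Let $W$ be the centred Wulff shape of volume one, $w=\mathcal W(W)$, and $\gamma=(d-1)/d$.

### 1.2 Previous results

For fixed $c$, Alexander, Biskup and Chayes [1] proved a volume-order large deviation principle (LDP) and found the bulk freezing line $h=h_+(c)$. At that resolution freezing is continuous.

In [2] they treated $c\sim\xi/L$ in a Wulff-shaped container, under an assumption on the Ising model when $d\ge3$. They proved a surface-order LDP and showed that a macroscopic crystal appears abruptly. In Section 2.4 of [2] they suggested that at larger concentrations a mesoscopic crystal appears at the transition, on a range of intermediate scales.

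That question requires Ising estimates for droplets much smaller than the container. In $d=2$ these are due to Dobrushin, Kotecký and Shlosman [15], Ioffe and Schonmann [18], and Biskup, Chayes and Kotecký [5]. The last paper treats the critical window in which a droplet competes with Gaussian fluctuations.

In $d\ge3$, the Wulff construction of Bodineau [6] and Cerf and Pisztora [11] concerns droplets of volume proportional to $n$. The critical window was analysed heuristically in [4]. I know of no earlier proof for it in $d\ge3$, and of no earlier answer to the question in [2].

### 1.3 Droplets

Given $\sigma$, open each edge that meets $\Lambda$ and joins equal spins with probability $p=1-e^{-2J}$, independently. Open all edges that miss $\Lambda$, and close the rest. This defines the Fortuin–Kasteleyn (FK) configuration $\omega$.

Let $r=\lceil\log^2L\rceil$. A cluster is *large* if its sup-norm diameter is at least $r$, and *small* otherwise. Let $D$ be the union of the large clusters of spin $-1$.

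For a length $\ell=\ell(L)$, put $s=\ell^{d-1}$ and
$$
\mu=\frac1{\ell^d}\sum_{x\in\Lambda}\frac{m_*-\sigma_x}{2m_*}\,\delta_{x/\ell},\qquad
\nu_S=\frac1{m_*\ell^d}\sum_{x\in S}\delta_{x/\ell},\qquad \nu=\nu_D .
$$
The total masses of $\mu$ and $\nu$ are
$$
X=\frac{m_*n-M}{2m_*\ell^d},\qquad V=\frac{|D|}{m_*\ell^d}.
$$
For a signed measure $\rho$, let $\|\rho\|$ be the supremum of $|\int\varphi\,d\rho|$ over 1-Lipschitz functions with $|\varphi|\le1$. Define $\|\rho\|_{\rm loc}$ in the same way, with $\varphi$ supported in a unit cube of arbitrary position. We identify $1_E$ with $1_E\,dx$.

**Definition.** For $\mathcal M\subset[0,\infty)$, property $\mathrm{Drop}(\mathcal M)$ means the following. For every $\delta>0$ there is $\alpha>0$ such that, for large $L$ and with probability at least $1-e^{-\alpha s}$, some set $E=z+\lambda^{1/d}W$ with $\lambda\in\mathcal M$ satisfies
$$
\|\nu-1_E\|\le\delta,\qquad \|\mu-1_E\|_{\rm loc}\le\delta .
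$$

So there is a single Wulff droplet of volume $\lambda\ell^d$, and the large minus clusters have total volume $o(\ell^d)$ away from it. The value $\lambda=0$ means that there is no droplet on scale $\ell$.

### 1.4 Results

For $m\in[-1,1]$ and $c\in(0,1)$, define $q_\pm\in(0,1)$ by
$$
\frac{q_+}{1-q_+}=e^\kappa\frac{q_-}{1-q_-},\qquad \frac{1+m}2q_++\frac{1-m}2q_-=c. \tag{1}
$$
Put
$$
\Sigma=\frac{1+m}2q_+(1-q_+)+\frac{1-m}2q_-(1-q_-),\qquad a(m,c)=\frac{(q_+-q_-)^2}{4\Sigma}.
$$
The bulk freezing line of [1] is $h_+(c)=\frac12\log\frac{1-q_+}{1-q_-}$, evaluated at $m=m_*$. With $a_L=a(m_*,c_L)$, define
$$
v_*=\left(\frac{w\,n\,(\chi+1/a_L)}{2d\,m_*^2}\right)^{d/(d+1)},\qquad u_*=\frac{(d+1)\,m_*a_Lv_*}{n}. \tag{2}
$$

**Theorem 1 (freezing).** Let $c_L\in(0,1)$ be a convergent sequence with $Lc_L(1-c_L)\to\infty$. Consider the solution at concentration $c_L$ and field $h_L=h_+(c_L)-b_Lu_*$.

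**(a)** Suppose $b_L\to b\in\mathbb R$, and take $\ell^d=v_*$. Put $x_b=(d+1)b/2$ and $\theta=\lim\chi a_L/(1+\chi a_L)\in[0,1)$. Then $(V,X)$ satisfies an LDP on $[0,\infty)\times\mathbb R$ with speed $s$ and rate function $\mathcal R-\min\mathcal R$, where
$$
\mathcal R(\lambda,x)=w\left[\lambda^\gamma+\frac{(x-\lambda)^2}{d\,\theta}+\frac{(x-x_b)^2}{d(1-\theta)}\right].
$$
When $\theta=0$, the middle term is $0$ for $x=\lambda$ and $+\infty$ otherwise.

**(b)** In the setting of (a):

- if $b<1$, then $\mathrm{Drop}(\{0\})$ holds;
- if $b=1$, then $\mathrm{Drop}(\{0,1\})$ holds;
- if $b>1$, then $\mathrm{Drop}(\{\lambda_b\})$ holds, where $\lambda_b>1$ is the larger root of $(d-1)\lambda^{-1/d}+2\lambda=(d+1)b$.

**(c)** If $b_L\to\infty$ and $b_Lv_*=o(n)$, then $\mathrm{Drop}(\{1\})$ holds with $\ell^d=\frac{d+1}2b_Lv_*$.

Thus freezing begins at distance $u_*$ below the bulk line, and the first crystal has volume $v_*$. For $c_L=L^{-\zeta}$ with $0<\zeta<1$, its linear size is of order $L^{(d+\zeta)/(d+1)}$. For fixed $c$ it is of order $L^{d/(d+1)}$.

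With minus boundary conditions, the same theorem holds for $-\sigma$ and describes the first brine pocket. One evaluates (1) at $m=-m_*$ to define $a_L$ and the melting line $h_-$, and takes $h_L=h_-(c_L)+b_Lu_*$.

Let $\mathbb P_\Lambda$ denote the zero-field Ising model with plus boundary conditions, together with its FK configuration.

**Theorem 2 (Ising droplet formation).** Let $v=v(L)$ be positive, with $v=o(n)$, and suppose that $m_*n-2m_*v$ is a possible value of $M$. Suppose that
$$
\frac{2m_*^2}{\chi w}\,\frac{v^{(d+1)/d}}n\longrightarrow\Delta\in(0,\infty].
$$
Put $\Phi_\Delta(\lambda)=\lambda^\gamma+\Delta(1-\lambda)^2$, with $\infty\cdot0=0$. Then
$$
v^{-\gamma}\log\mathbb P_\Lambda(M=m_*n-2m_*v)\longrightarrow-w\min_{\lambda\ge0}\Phi_\Delta(\lambda).
$$
Conditionally on this value of $M$, property $\mathrm{Drop}(\operatorname{argmin}\Phi_\Delta)$ holds with $\ell^d=v$.

Let $\Delta_c=\frac1d\big(\frac{d+1}2\big)^{(d+1)/d}$. For $\Delta<\Delta_c$ the only minimizer is $0$. At $\Delta_c$ the minimizers are $0$ and $2/(d+1)$. For $\Delta>\Delta_c$ the minimizer is unique and exceeds $2/(d+1)$.

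The new content of Theorem 2 is the case $d\ge3$. For planar squares, [5, 18] give finer geometric information, including logarithmic bounds on all secondary droplets. I do not prove such bounds here, and I do not decide between the two alternatives exactly at threshold.

Both theorems follow from a joint estimate for the droplet and the background fluctuation
$$
g=\frac{M+2|D|-m_*n}{\sqrt{\chi ns}} .
$$
Let $\mathcal K_t=\{1_E: E\subset\mathbb R^d\text{ bounded},\ \mathcal W(E)\le t\}$. Distances to $\mathcal K_t$ are measured in $\|\cdot\|$.

**Theorem 3.** Suppose that, for some constant $C$,
$$
C^{-1}L^{d/(d+1)}\le\ell=o(L). \tag{3}
$$
For all $t,y\ge0$ and $\delta>0$,
$$
\limsup_{L\to\infty} s^{-1}\log\mathbb P_\Lambda\big(\operatorname{dist}(\nu,\mathcal K_t)>\delta,\ |g|\ge y\big)\le-t-y^2/2. \tag{4}
$$
For all $\lambda\ge0$, $y\in\mathbb R$ and $\delta>0$,
$$
\liminf_{L\to\infty} s^{-1}\log\mathbb P_\Lambda\big(\|\nu-1_{\lambda^{1/d}W}\|<\delta,\ |g-y|<\delta\big)\ge-w\lambda^\gamma-y^2/2. \tag{5}
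$$

The proof confines almost all of $D$ to boundedly many boxes of side $O(\ell)$ and cuts it at their boundaries. A cluster-counting identity and ratio mixing then reduce each box to the macroscopic Wulff theorem. The rest of the container supplies the Gaussian term.

Separating droplets from background fluctuations follows [5, 15, 18], and the coarse graining follows [11, 19]. The confinement is a concentration-compactness argument in the style of P.-L. Lions. The cut is related to the minimal-section argument in [6].

## 2. Notation and cited results

Lattice distances are in the sup norm. The cube $Q_k(x)$ consists of the sites within distance $k$ of $x$, and $Q_k=Q_k(0)$. The $k$-neighbourhood of a set $U$ is $U^{+k}$. An edge is *inside* $U$ if both its endpoints are in $U$. The set $\partial U$ consists of the edges with exactly one endpoint in $U$. Positive constants $C,\alpha$ do not depend on $L$ and may change from line to line.

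Let $\phi$ be the infinite-volume FK measure with parameters $(p,2)$, which is unique [8]. Let $\phi^0_U$ be the free measure on the edges inside $U$. Let $\phi_U$ be the wired measure, in which all edges missing $U$ are open.

Attach independent uniform signs, called *marks*, to the sites. Give each finite cluster the mark of its lexicographically first site, and give the infinite cluster spin $+1$. From $\phi_U$ and $\phi$ this produces the Edwards–Sokal measures $\mathbb P_U$ and $\mathbb P$.

We use the domain Markov property and monotonicity in boundary conditions. We also use finite energy: an edge that is not fixed by the boundary condition is closed with conditional probability at least $e^{-2J}$. The following four results hold for all $d\ge2$ and $J>J_c$.

**(G) Good boxes** ([19] with [7]; [12] for $d=2$). With $\phi$-probability tending to one as $k\to\infty$, the configuration inside $Q_k$ has exactly one cluster of diameter at least $k/2$, and this cluster meets $Q_{k/4}$ and all faces of $Q_k$.

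**(M) Ratio mixing** ([16, Corollary 1.4]; [3] for $d=2$). If $A$ depends on the edges inside $Q_k$, and $B$ on the edges not inside $Q_{2k}$, then
$$
|\phi(A\cap B)-\phi(A)\phi(B)|\le Ce^{-\alpha k}\phi(A)\phi(B).
$$

**(W) Macroscopic Wulff theorem** ([6, 11] with [7, 8]; see [9, 10] for accounts that include $d=2$). Fix $K,t,\delta>0$. Let $Q=Q_{K\ell}$, and define $\mu$ with $Q$ in place of $\Lambda$. As $\ell\to\infty$,
$$
\mathbb P_Q\big(\|\mu-1_E\|\ge\delta\text{ for all }E\subset[-K,K]^d\text{ with }\mathcal W(E)<t\big)\le e^{-(t-o(1))s}.
$$
If $\lambda^{1/d}W\subset(-K,K)^d$, then
$$
\mathbb P_Q\big(\|\mu-1_{\lambda^{1/d}W}\|<\delta\big)\ge e^{-(w\lambda^\gamma+o(1))s}.
$$
These are weak-topology consequences of the surface-order LDP for the magnetization profile in a cube.

**(S) Wulff inequality and its stability** [17]. For $0<|E|<\infty$,
$$
\mathcal W(E)\ge w|E|^\gamma\left(1+\alpha\inf_z\frac{|E\triangle(z+|E|^{1/d}W)|^2}{|E|^2}\right).
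$$

We record two consequences of (M). Both $\phi^0_{Q_{2k}}$ and $\phi_{Q_{2k}}$ arise by conditioning $\phi$ on edges not inside $Q_{2k}$. Hence, for large $k$ and every event $A$ depending on the edges inside $Q_k$,
$$
\phi^0_{Q_{2k}}(A)\le2\,\phi_{Q_{2k}}(A). \tag{6}
$$

Next, let $U$ be a cube and impose any boundary condition on $U^{+2r}$. The resulting law of the edges inside $U^{+r}$ differs from their law under $\phi$ by at most
$$
C|U^{+r}|e^{-\alpha r} \tag{7}
$$
in total variation. Indeed, both laws dominate $\phi^0_{U^{+2r}}$. By (M) and monotonicity, the three laws give each edge inside $U^{+r}$ the same probability up to $Ce^{-\alpha r}$. Monotone couplings and a union bound give (7).

From now on we assume (3). The symbol $\Lambda'$ stands for either $\Lambda$ or $Q_{K\ell}$ with $K$ fixed, always with the same $r$ and $\ell$. By convexity, $O(jL^{d-1})$ sites of $\Lambda'$ lie within distance $j$ of its complement. Since $d^2/(d+1)>d-1$, assumption (3) gives
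$$
rL^{d-1}=o(\ell^d),\qquad rL^{d-1}=o(\sqrt{ns}). \tag{8}
$$
A sequence of random variables $\xi_L$ is *negligible* if $s^{-1}\log\Pr(|\xi_L|>\varepsilon)\to-\infty$ for every $\varepsilon>0$.

## 3. Large clusters

Put $Y_x=\sigma_x$ if the cluster of $x$ is small, and $Y_x=1$ otherwise. Then $Y_x$ depends only on the edges and marks inside $Q_r(x)$, and
$$
\sigma_x=Y_x-2\cdot1_D(x). \tag{9}
$$

Let $N$ be the number of large finite clusters. For $S\subset\Lambda'$, let $A_S$ be the event that $\partial S$ is closed and all clusters in $S$ are large. We use two properties of these events.

*Comparison.* Given that $\partial S$ is closed, the edges inside $S$ have law $\phi^0_S$, whatever the boundary condition. The event that $\partial S$ is closed is decreasing. So lowering the boundary condition increases the probability of $A_S$. It also increases the expectation of $1_{A_S}$ times any nonnegative function of the edges inside $S$.

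*Counting.* Given $\omega$ and the spins of the small clusters, $D$ is uniform among the $2^N$ sets $S$ for which $A_S$ occurs. Hence, for every family $\mathcal S$ of subsets of $\Lambda'$ and every event $F$ determined by $Y$,
$$
\sum_{S\in\mathcal S}\mathbb P_{\Lambda'}(A_S\cap F)=\mathbb E_{\Lambda'}\big[2^N;\,D\in\mathcal S,\ F\big]. \tag{10}
$$

**Lemma 4.** The following hold for large $L$.

1. The $\phi$-probability that the cluster of $0$ is large and finite is at most $Ce^{-\alpha r}$.
2. For each fixed $q>1$, we have $\mathbb E_{\Lambda'}2^{qN}\le2$.
3. Given $t,\varepsilon>0$, there are constants $A,j_0$ such that the following has $\mathbb P_\Lambda$-probability at least $1-e^{-ts}$: $|D|\le A\ell^d$, and at most $j_0$ cubes $Q_\ell(x)$ with $x\in\Lambda$ cover all but $\varepsilon\ell^d$ sites of $D$.

*Proof.* We first work under $\phi$. Fix a large even $k$ and tile the lattice by the cells $T_z=kz+[-k/2,k/2)^d$. Call $z$ *good* if the event in (G) occurs in $Q_k(kz)$, and *bad* otherwise.

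Apply (M) within one residue class modulo $4$. This shows that any given set $\Gamma'$ is entirely bad with probability at most $\rho^{|\Gamma'|}$, where $\rho\to0$ as $k\to\infty$.

For a large finite cluster $\mathcal C$, let $\bar{\mathcal C}=\{z:T_z\cap\mathcal C\ne\emptyset\}$. This set is connected. If $z\in\bar{\mathcal C}$ is good, then $\mathcal C$ contains the distinguished cluster of $Q_k(kz)$. That cluster crosses the overlap with each neighbouring box, so every good neighbour of $z$ is also in $\bar{\mathcal C}$. Thus each edge of $\partial\bar{\mathcal C}$ has a bad endpoint.

Let $H_{\mathcal C}$ be $\bar{\mathcal C}$ together with the finite components of its complement. Then $\partial H_{\mathcal C}\subset\partial\bar{\mathcal C}$. Let $\Gamma_{\mathcal C}$ be the set of bad endpoints of edges of $\partial H_{\mathcal C}$.

The outer vertex boundary of $H_{\mathcal C}$ is connected by steps of sup-norm length one [14, 21]. So $\Gamma_{\mathcal C}$ is *3-connected*, meaning connected by steps of length at most three. Its diameter is at least that of $\bar{\mathcal C}$, which gives $|\Gamma_{\mathcal C}|\ge r/(3k)$.

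At most $C_d^{\,j}$ 3-connected sets of size $j$ contain a given point. Fix $k$ so that $eC_d\rho\le1/2$. If $0\in\mathcal C$ and $|\Gamma_{\mathcal C}|=j$, then $\Gamma_{\mathcal C}$ lies within distance $Cj$ of the origin. Summing over $j\ge r/(3k)$ proves part 1.

Now consider all large finite clusters contained in $\Lambda'$. Let $N^*$ be their number and $D^*$ their union. Put $\Gamma=\bigcup\Gamma_{\mathcal C}$ and $H=\bigcup H_{\mathcal C}$. Summing over the possible 3-connected components of $\Gamma$ gives
$$
\mathbb E\,e^{|\Gamma|}\le\exp\Big(CL^d\sum_{j\ge r/(3k)}(eC_d\rho)^j\Big)\le2. \tag{11}
$$
A point $z$ belongs to $\Gamma_{\mathcal C}$ only if $\mathcal C$ meets $T_z$ or a neighbouring cell. Therefore $N^*\le C|\Gamma|/r$.

Let $N(S)$ be the number of clusters in $S$. The binomial theorem and comparison give
$$
\mathbb E_{\Lambda'}2^{qN}=\sum_{S\subset\Lambda'}\mathbb E_{\Lambda'}\big[(2^q-1)^{N(S)};A_S\big]\le\mathbb E\,2^{qN^*}\le\mathbb E\,e^{|\Gamma|}\le2 .
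$$
This proves part 2.

For part 3, suppose $|\Gamma|\le(2t+2)s$. Then $|\partial H|\le2d|\Gamma|\le C_ts$, so the isoperimetric inequality gives $|H|\le C_t'\ell^d$. The cells indexed by $H$ cover $D^*$. Hence $|D^*|\le A\ell^d$ for a constant $A$.

Tile the lattice of cell indices by cubes $U$ of side $\lfloor\ell/k\rfloor$. For $\eta\in(0,1/2)$, call $U$ *light* if $|H\cap U|\le\eta|U|$. For a light cube, the relative isoperimetric inequality [14] bounds $|H\cap U|^\gamma$ by $C$ times the number of edges of $\partial H$ inside $U$. Thus
$$
\sum_{U\text{ light}}|H\cap U|\le C\eta^{1/d}\ell\,|\partial H| .
$$
For small $\eta$, the light cubes therefore account for at most $\varepsilon\ell^d$ sites of $D^*$. The number of other cubes is at most $|H|/(\eta|U|)$, which is bounded by a constant $j_0$.

So every subset of $D^*$ has the property stated in part 3. Let $\mathcal S$ be the family of subsets of $\Lambda$ that lack it. By comparison, (11), and the bound $2^{N^*}\le e^{|\Gamma|/2}$,
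$$
\mathbb P_\Lambda(D\in\mathcal S)\le\sum_{S\in\mathcal S}\phi(A_S)\le\mathbb E\big[2^{N^*};|\Gamma|>(2t+2)s\big]\le2e^{-(t+1)s}.\qquad\square
$$

Combining (10), part 2 and Hölder's inequality, we get for each fixed $q>1$ and large $L$,
$$
\mathbb P_{\Lambda'}(D\in\mathcal S,F)\le\sum_{S\in\mathcal S}\mathbb P_{\Lambda'}(A_S\cap F)\le2\,\mathbb P_{\Lambda'}(D\in\mathcal S,F)^{1-1/q}. \tag{12}
$$
This lets us apply comparison to events about $D$ that are not monotone.

## 4. The background field

Put $G_U=\sum_{x\in U}(Y_x-m_*)$. By (9), $g=G_\Lambda/\sqrt{\chi ns}$.

**Lemma 5.**

1. Under $\mathbb P_{\Lambda'}$, the variable $\|\mu-\nu\|_{\rm loc}$ is negligible. Consequently (W) also holds with $\nu$ in place of $\mu$.
2. Fix $j_0$ and $K$, and let $B$ be a union of at most $j_0$ cubes of radius at most $K\ell$. There is a function $g_B$ of $Y$, depending only on the marks and on edges that miss $B$, such that under $\mathbb P_\Lambda$ the difference $g-g_B$ is negligible and
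$$
s^{-1}\log\mathbb E_\Lambda e^{\zeta sg_B}\to\zeta^2/2\qquad(\zeta\in\mathbb R).
$$
Both assertions are uniform in $B$.

By the Gärtner–Ellis theorem, part 2 implies that $g_B$ and $g$ satisfy an LDP with speed $s$ and rate $y^2/2$.

*Proof.* Call $x$ *deep* if $Q_{2r}(x)\subset\Lambda'$. Split a set $U$ of deep sites into its $(5r)^d$ residue classes modulo $5r$. By (7) and Lemma 4(1), the conditional mean of $Y_x-m_*$, given the other variables in its class, has absolute value at most $1/|\Lambda'|$.

Apply Hoeffding's lemma successively within each class, and Hölder's inequality across the classes. This gives $\mathbb E_{\Lambda'}e^{\zeta G_U}\le\exp\big((5r)^d\zeta^2|U|/2+|\zeta|\big)$ for all real $\zeta$. Hence
$$
\mathbb P_{\Lambda'}(|G_U|>u+1)\le2\exp\Big(-\frac{u^2}{2(5r)^d|U|}\Big). \tag{13}
$$

*Part 1.* Tile the lattice by cubes $U$ of side $\lfloor\varepsilon\ell\rfloor$. By (8), the sites that are not deep contribute $o(\ell^d)$ to each $G_{U\cap\Lambda'}$. Since $\ell^d/r^d\gg s$, inequality (13) and a union bound show that $\ell^{-d}\max_U|G_{U\cap\Lambda'}|$ is negligible.

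Approximate a test function by a constant on each rescaled tile. By (9),
$$
\|\mu-\nu\|_{\rm loc}\le C\varepsilon+C\varepsilon^{-d}\ell^{-d}\max_U|G_{U\cap\Lambda'}| .
$$
As $\varepsilon$ is arbitrary, $\|\mu-\nu\|_{\rm loc}$ is negligible. For measures on $[-K,K]^d$, a partition of unity gives $\|\cdot\|\le C_K\|\cdot\|_{\rm loc}$. This transfers (W) to $\nu$.

*Part 2.* Let $R=r^{d+2}$ and $U_z=(R+5r)z+\{0,\dots,R-1\}^d$. The enlarged cubes $U_z^{+2r}$ are disjoint. Let $Z$ be the set of $z$ with $U_z^{+2r}\subset\Lambda$.

Under $\mathbb P$, the sum $\sum_{x\in U_z}(\sigma_x-m_*)$ has mean zero and variance $(\chi+o(1))R^d$. By Lemma 4(1), it equals $G_{U_z}$ except with probability smaller than any power of $L$. The error in (7) is also smaller than any power of $L$.

Fix $\zeta\ne0$ and put $\zeta_L=\zeta\sqrt{s/(\chi n)}$. For large $L$ we have $L^{-d}\le|\zeta_L|\le L^{-1/2}$. Taylor expansion gives, uniformly in $z\in Z$ and in the conditioning,
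$$
\mathbb E_\Lambda\big[e^{\zeta_LG_{U_z}}\,\big|\,G_{U_{z'}},\ z'\in Z\setminus\{z\}\big]=1+(1+o(1))\,\chi\zeta_L^2R^d/2 .
$$
The cubic remainder here is $O(|\zeta_L|^3R^{3d})=o(\zeta_L^2R^d)$. So, uniformly in $Z'\subset Z$,
$$
\log\mathbb E_\Lambda\exp\Big(\zeta_L\sum_{z\in Z'}G_{U_z}\Big)=(1+o(1))\,\frac{\zeta^2s}2\,\frac{|Z'|R^d}n. \tag{14}
$$

Let $Z_B=\{z\in Z:U_z^{+2r}\cap B=\emptyset\}$, and define
$$
g_B=(\chi ns)^{-1/2}\sum_{z\in Z_B}G_{U_z}.
$$
Since $\ell=o(L)$, we have $|Z_B|R^d/n\to1$. Thus (14) gives the stated limit.

The difference $g-g_B$ has three parts, each negligible.

- The cubes indexed by $Z\setminus Z_B$ have total volume $o(n)$. Use (14) and the exponential Chebyshev inequality with $|\zeta|$ arbitrarily large.
- The remaining deep sites number $O(nr/R)$. By (13), their contribution exceeds $\varepsilon$ with probability at most $2e^{-\alpha\varepsilon^2rs}$.
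- The sites that are not deep contribute $o(1)$, by (8). $\square$

## 5. Proof of Theorem 3

### Lower bound

Choose $K$ with $\lambda^{1/d}W\subset(-K,K)^d$. For large $L$, the cube $B=Q_{K\ell}$ lies in $\Lambda$. Put
$$
\mathcal S=\{S\subset B:\|\nu_S-1_{\lambda^{1/d}W}\|<\delta\},\qquad F=\{|g_B-y|<\delta/2\}.
$$
Given the marks and the edges that miss $B$, the law of the remaining edges is dominated by $\phi_B$. Comparison gives $\mathbb P_\Lambda(A_S\cap F)\ge\phi_B(A_S)\,\mathbb P_\Lambda(F)$. By (W) and Lemma 5,
$$
\sum_{S\in\mathcal S}\mathbb P_\Lambda(A_S\cap F)\ge\mathbb P_B(D\in\mathcal S)\,\mathbb P_\Lambda(F)\ge e^{-(w\lambda^\gamma+y^2/2+o(1))s}.
$$
Apply the second inequality of (12), let $L\to\infty$, and then let $q\to\infty$. This gives the same exponential lower bound for $\mathbb P_\Lambda(D\in\mathcal S,F)$. Since $g-g_B$ is negligible, (5) follows.

### Upper bound

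Fix $\eta>0$. Apply Lemma 4(3) with exponent $t+y^2+1$ and $\varepsilon=m_*\delta/4$, obtaining $A$ and $j_0\ge1$. Its exceptional event is too unlikely to affect (4), so we discard it. Choose $K_0\ge1$ with
$$
4dJA/K_0\le\eta/j_0 . \tag{15}
$$
Consider a remaining configuration with $\operatorname{dist}(\nu,\mathcal K_t)>\delta$.

**Step 1: separated boxes.** Start with the centres supplied by Lemma 4(3) and with $K=K_0$. Whenever two centres are within distance $10K\ell$, delete one of them and replace $K$ by $11K$.

This ends with a value $K\in\{11^iK_0:0\le i\le j_0\}$ and centres $x_1,\dots,x_j$ at mutual distances greater than $10K\ell$. The cubes $Q_{K\ell}(x_i)$ cover all but $\varepsilon\ell^d$ sites of $D$. The cubes $B_i^*=Q_{4K\ell}(x_i)$ are disjoint.

**Step 2: cutting.** Since $|D|\le A\ell^d$, there is an integer $k_i\in[K\ell,2K\ell-1]$ such that at most $2As/K$ sites of $D$ are at distance exactly $k_i$ from $x_i$. Put $B_i=Q_{k_i}(x_i)$.

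Consider the clusters of the configuration restricted to the edges inside $B_i$. Let $S_i$ be the union of those that are large and contained in $D$. At most $2dAs/K$ edges of $\partial S_i$ belong to $\partial B_i$, and all other edges of $\partial S_i$ are closed.

Every site of $(D\cap B_i)\setminus S_i$ is within distance $r$ of the complement of $B_i$. There are $O(rs)=o(\ell^d)$ such sites. So for large $L$,
$$
\Big\|\nu-\sum_i\nu_{S_i}\Big\|\le\delta/2. \tag{16}
$$

**Step 3: dividing the cost.** For $S\subset B_i^*$, define
$$
t_i(S)=\inf\Big\{\mathcal W(E):E\subset x_i/\ell+[-4K,4K]^d,\ \|\nu_S-1_E\|<\frac\delta{2j_0}\Big\},
$$
with $\inf\emptyset=\infty$.

We claim that $\sum_it_i(S_i)\ge t$. Otherwise, choose sets $E_i$ admissible in these infima with $\sum_i\mathcal W(E_i)<t$. They lie in disjoint cubes. By (16), their union $E$ satisfies $\|\nu-1_E\|\le\delta$ and $\mathcal W(E)<t$, a contradiction.

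Round $\min(t_i(S_i),t)$ down to a multiple $\tau_i$ of $\eta/j_0$. Then $\sum_i\tau_i\ge t-\eta$.

The data $\big(K,j,(x_i,k_i,\tau_i)_{i\le j}\big)$ take only $L^{O(1)}=e^{o(s)}$ values. It therefore suffices to bound the probability for fixed data, uniformly in the data.

**Step 4: one box.** Let $\mathcal S_i$ be the family of sets $S\subset B_i\cap\Lambda$ such that
$$
t_i(S)\ge\tau_i,\qquad |\partial S\cap\partial B_i|\le2dAs/K .
$$
Let $A_S'$ be the event that $\partial S\setminus\partial B_i$ is closed and all clusters of the configuration inside $S$ are large. By Steps 2 and 3, the event $F_i=\bigcup_{S\in\mathcal S_i}A_S'$ occurs. It depends only on the edges inside $B_i$.

Let $\mathcal F_i$ be the $\sigma$-field generated by the marks and the edges not inside $B_i^*$. For $S\in\mathcal S_i$, finite energy and (15) give
$$
\mathbb P_\Lambda(A_S'\mid\mathcal F_i)\le e^{\eta s/j_0}\,\mathbb P_\Lambda(A_S\mid\mathcal F_i).
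$$

The conditional law of the edges inside $B_i^*$ dominates $\phi^0_{B_i^*}$. This remains true when $B_i^*$ is not contained in $\Lambda$, because edges that miss $\Lambda$ are open. The event $A_S$ depends only on the edges inside $Q_{2K\ell}(x_i)$. So comparison and (6) give
$$
\mathbb P_\Lambda(A_S\mid\mathcal F_i)\le\phi^0_{B_i^*}(A_S)\le2\,\phi_{B_i^*}(A_S).
$$

Sum over $S\in\mathcal S_i$ and apply (12) in $B_i^*$:
$$
\mathbb P_\Lambda(F_i\mid\mathcal F_i)\le4e^{\eta s/j_0}\,\mathbb P_{B_i^*}\big(t_i(D)\ge\tau_i\big)^{1-1/q}.
$$
By (W) for $\nu$, the last probability is at most $e^{-(\tau_i-o(1))s}$. Since $q$ is arbitrary,
$$
\mathbb P_\Lambda(F_i\mid\mathcal F_i)\le e^{-(\tau_i-\eta/j_0-o(1))s}. \tag{17}
$$
This is uniform in the data, by translation invariance and because $K$ and $\tau_i$ range over fixed finite sets.

**Step 5: all boxes and the background.** Put $B=\bigcup_iB_i^*$. The variable $g_B$ and the events $F_{i'}$ with $i'\ne i$ are $\mathcal F_i$-measurable. Applying (17) successively, and then Lemma 5(2), gives
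$$
\mathbb P_\Lambda\Big(\bigcap_iF_i,\ |g_B|\ge y-\eta\Big)\le\exp\Big\{-\Big(t-2\eta+\tfrac12(y-\eta)_+^2-o(1)\Big)s\Big\}.
$$
The difference $g-g_B$ is negligible, uniformly in the data. Sum over the data and let $\eta\downarrow0$. This proves (4). $\square$

## 6. Tilted measures and proof of Theorem 2

By (9),
$$
X=V-\beta_Lg,\qquad \beta_L^2=\frac{\chi n}{4m_*^2\ell^{d+1}},\qquad\beta_L>0 . \tag{18}
$$
In this section we assume $\beta_L\to\beta\in[0,\infty)$.

If $V\ge\lambda>\lambda'\ge0$, then (S) gives $\operatorname{dist}(\nu,\mathcal K_{w(\lambda')^\gamma})\ge\lambda-\lambda'$. Hence (4) implies, for $\lambda,y\ge0$,
$$
\mathbb P_\Lambda(V\ge\lambda,\ |g|\ge y)\le e^{-(w\lambda^\gamma+y^2/2-o(1))s}.
$$
For $\lambda=0$ this follows from Lemma 5 instead. The bound gives exponential tightness and the local upper bounds, and (5) gives the matching lower bounds.

Therefore $(V,g)$ satisfies an LDP with speed $s$ and rate $w\lambda^\gamma+y^2/2$. By contraction, $X$ satisfies an LDP with rate
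$$
I(x)=\inf\{w\lambda^\gamma+y^2/2:\lambda\ge0,\ \lambda-\beta y=x\}.
$$

The next lemma passes from intervals to exact values of $M$. It flips the spins in part of a box, in the spirit of the surface-order lower bound of [20].

**Lemma 6.** If $x_L\to1$ and each $x_L$ is a possible value of $X$, then $\mathbb P_\Lambda(X=x_L)\ge e^{-(I(1)+o(1))s}$.

*Proof.* Fix $\varepsilon\in(0,1)$. Scaling $(\lambda,y)$ shows that $I(1-\varepsilon/2)\le I(1)$. So the event $\{x_L-\varepsilon\le X\le x_L\}$ has probability at least $e^{-(I(1)+o(1))s}$.

Tile the lattice by cubes of side $j=\lceil(2\varepsilon)^{1/d}\ell\rceil$. The tiles contained in $\Lambda$ cover all but $o(n)$ of its sites. On the event above, $M=(m_*+o(1))n$, so one of these tiles has total spin at least $m_*j^d/2$. Flipping that whole tile increases $X$ by at least $\varepsilon$.

Flip its spins one at a time, in lexicographic order. Each flip changes $M$ by $\pm2$, so at some stage $X=x_L$. Stop there.

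The flipped set is a union of at most $d$ boxes and has at most $2d^2j^{d-1}$ boundary edges. The Ising weight thus falls by a factor of at most $e^{C\varepsilon^\gamma s}$. The flipped set is either empty or determined by its last site, so the map is at most $(n+1)$-to-one. It follows that
$$
\mathbb P_\Lambda(X=x_L)\ge e^{-(I(1)+C\varepsilon^\gamma+o(1))s}.
$$
Let $\varepsilon\downarrow0$. $\square$

**Lemma 7.** Let $\Theta_L$ be $[0,\infty]$-valued functions on the possible values of $X$. Let $\Theta:\mathbb R\to[0,\infty]$ be lower semicontinuous, and suppose that $\liminf\Theta_L(x_L)\ge\Theta(x)$ whenever $x_L\to x$. Put
$$
\mathcal H(\lambda,y)=w\lambda^\gamma+y^2/2+\Theta(\lambda-\beta y),\qquad \mathcal H_0=\min_{\lambda\ge0,\ y\in\mathbb R}\mathcal H(\lambda,y).
$$
Suppose that $\mathcal H_0<\infty$ and
$$
\mathcal Z_L:=\mathbb E_\Lambda e^{-s\Theta_L(X)}\ge e^{-(\mathcal H_0+o(1))s}.
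$$
Then $s^{-1}\log\mathcal Z_L\to-\mathcal H_0$. Moreover, the measure $\mathcal Z_L^{-1}e^{-s\Theta_L(X)}\mathbb P_\Lambda$ satisfies $\mathrm{Drop}(\mathcal M)$, where $\mathcal M$ is the set of first coordinates of minimizers of $\mathcal H$.

*Proof.* Since $\Theta_L\ge0$, exponential tightness lets us restrict $(V,g)$ to a compact set. Covering that set by small neighbourhoods and using the LDP gives the upper bound on $\mathcal Z_L$.

Fix $\delta>0$. Let $\mathcal B$ be the event that $\|\nu-1_{z+\lambda^{1/d}W}\|>\delta$ for all $z$ and all $\lambda\in\mathcal M$. We claim that each point $(\lambda,y)$ has a neighbourhood $O$ with
$$
\limsup s^{-1}\log\mathbb E_\Lambda\big[e^{-s\Theta_L(X)};\ (V,g)\in O,\ \mathcal B\big]<-\mathcal H_0. \tag{19}
$$
If $\mathcal H(\lambda,y)>\mathcal H_0$, this follows from the LDP and the assumption on $\Theta_L$.

Suppose instead that $(\lambda,y)$ is a minimizer. By (S), there is $\eta\in(0,\delta/2)$ such that every set $E$ with
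$$
\big||E|-\lambda\big|\le2\eta,\qquad \mathcal W(E)\le w\lambda^\gamma+\eta
$$
satisfies $|E\triangle(z+\lambda^{1/d}W)|\le\delta/2$ for some $z$. For $\lambda=0$ this is immediate.

On $\mathcal B\cap\{|V-\lambda|\le\eta\}$, it follows that $\operatorname{dist}(\nu,\mathcal K_{w\lambda^\gamma+\eta})\ge\eta$. By (4), the left side of (19) is then at most $-\mathcal H_0-\eta/2$ once $O$ is small enough. This proves the claim.

A finite cover now shows that $\mathcal B$ has tilted probability at most $e^{-\alpha s}$. Finally, the tilted density is at most $e^{Cs}$, so $\|\mu-\nu\|_{\rm loc}$ remains negligible under the tilted measure. $\square$

**Proof of Theorem 2.** Take $\ell^d=v$. Then (3) holds, $\beta^2=1/(2w\Delta)$, and $I(1)=w\min\Phi_\Delta$.

Apply Lemma 7 with $\Theta_L=\Theta$ equal to $0$ at $x=1$ and to $\infty$ elsewhere. Lemma 6 supplies the required lower bound on $\mathcal Z_L$. This proves both probabilistic assertions.

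For finite $\Delta$,
$$
\Phi_\Delta(\lambda)-\Phi_\Delta(0)=\lambda\big(\lambda^{-1/d}+\Delta\lambda-2\Delta\big).
$$
The bracket is smallest at $\lambda=(d\Delta)^{-d/(d+1)}$, where it equals $\Delta((d+1)\lambda-2)$. This identifies $\Delta_c$ and the minimizers for $\Delta\le\Delta_c$.

The derivative $\Phi_\Delta'$ is strictly convex, so $\Phi_\Delta$ has at most one local minimum in $(0,\infty)$. For $\Delta>\Delta_c$ this is the global minimum. It lies above $2/(d+1)$ because $\Phi_\Delta'(2/(d+1))<0$. $\square$

## 7. Proof of Theorem 1

**Summing over the salt.** Write $c=c_L$ and $m=M/n$. Given the spins, the total weight $\Xi(M)$ of the salt configurations is the coefficient of $z^{cn}$ in
$$
(1+z)^{n(1+m)/2}(1+e^{-\kappa}z)^{n(1-m)/2}.
$$
Define
$$
f(m)=\min_{z>0}\Big[\frac{1+m}2\log(1+z)+\frac{1-m}2\log(1+e^{-\kappa}z)-c\log z\Big].
$$
The minimizer is $z=q_+/(1-q_+)$, with $q_\pm$ as in (1).

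The ratio $\Xi(M)e^{-nf(m)}$ is the probability that a sum of $n$ independent Bernoulli variables, with parameters $q_\pm$, equals its mean $cn$. An integer mean of such a sum is a mode [13]. Therefore
$$
(n+1)^{-1}e^{nf(m)}\le\Xi(M)\le e^{nf(m)}. \tag{20}
$$

Differentiating (1) gives $\frac{d\log z}{dm}=-\frac{q_+-q_-}{2\Sigma}$. It follows that
$$
f'(m)=\frac12\log\frac{1-q_-}{1-q_+},\qquad f''(m)=-a(m,c).
$$

By (1), $q_\pm\asymp c$ and $1-q_\pm\asymp1-c$, with constants depending only on $\kappa$. Also $q_+-q_-=(1-e^{-\kappa})q_+(1-q_-)$. So $\Sigma$ and $q_+-q_-$ are both of order $c(1-c)$, and $d\log z/dm$ is bounded. The logarithms of $q_\pm$ and $1-q_\pm$ are 1-Lipschitz functions of $\log z$. Hence, uniformly in $m$ and $c$,
$$
a(m,c)\asymp c(1-c),\qquad a(m,c)=a(m_*,c)\,e^{O(|m-m_*|)}. \tag{21}
$$

In particular, $v_*^{(d+1)/d}\asymp L^d/(c_L(1-c_L))$. The hypotheses of Theorem 1 therefore imply (3), both for the scale in (a) and (b) and for the scale in (c).

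**The tilt.** The function $F(m)=h_Lm+f(m)$ is strictly concave, with $F'(m_*)=-b_Lu_*$. We have
$$
b_Lu_*/a_L=(d+1)m_*b_Lv_*/n\to0.
$$
By (21), $F$ attains its maximum at
$$
\bar m=m_*-\frac{2m_*\ell^d}n\,\bar x_L,\qquad \bar x_L=(1+o(1))\,\frac{(d+1)b_Lv_*}{2\ell^d}.
$$

The law of $(\sigma,\omega)$ in the solution is $\mathbb P_\Lambda$ tilted by $e^{-s\Theta_L(X)}$, where
$$
s\,\Theta_L(X)=nF(\bar m)-h_LM-\log\Xi(M).
$$
By (20), $\Theta_L\ge0$. Taylor's formula, (20) and (21) give, uniformly for bounded $x$,
$$
\Theta_L(x)=(1+o(1))\,\frac{2m_*^2a_L\ell^{d+1}}n\,(x-\bar x_L)^2+o(1). \tag{22}
$$

**Part (a).** Here $\ell^d=v_*$. By (2), (18) and (22),
$$
\beta^2=\frac{d\,\theta}{2w},\qquad \Theta_L(x)\to\Theta(x)=\frac{w\,(x-x_b)^2}{d(1-\theta)}
$$
locally uniformly. Since $\Theta_L\ge0$ and $\Theta$ is continuous, Varadhan's lemma applies to the LDP for $(V,g)$. It gives $s^{-1}\log\mathcal Z_L\to-\mathcal H_0$ and an LDP under the tilted measure with rate $\mathcal H-\mathcal H_0$. Contraction through $x=\lambda-\beta y$ gives the rate $\mathcal R-\min\mathcal R$.

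**Part (b).** The hypotheses of Lemma 7 have just been verified. Minimizing $\mathcal R$ over $x$ leaves $w\Psi(\lambda)$, where
$$
\Psi(\lambda)=\lambda^\gamma+\frac{(\lambda-x_b)^2}d,\qquad
\Psi(\lambda)-\Psi(0)=\lambda\Big(\lambda^{-1/d}+\frac\lambda d-\frac{d+1}d\,b\Big).
$$
The function $\lambda^{-1/d}+\lambda/d$ has minimum $(d+1)/d$, attained only at $\lambda=1$. So the set of minimizers of $\Psi$ is $\{0\}$ for $b<1$ and $\{0,1\}$ for $b=1$.

For $b>1$, the minimum is attained at the larger zero of the strictly convex function $\Psi'$. That zero is $\lambda_b$, and it exceeds $1$ because $\Psi'(1)<0$.

**Part (c).** Now $\beta=0$ and $\bar x_L\to1$. The coefficient in (22) is of order $b_L^{(d+1)/d}$, which tends to infinity. We may therefore take $\Theta$ equal to $0$ at $x=1$ and to $\infty$ elsewhere. Then $\mathcal H_0=I(1)=w$ and $\mathcal M=\{1\}$.

Choose the possible value of $M$ nearest to $n\bar m$, and let $x_L$ be the corresponding value of $X$. Then $x_L\to1$, and $s\Theta_L(x_L)=O(\log n)$ by (20) and (21). Lemma 6 gives $\mathcal Z_L\ge e^{-(w+o(1))s}$, and Lemma 7 gives $\mathrm{Drop}(\{1\})$.

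For minus boundary conditions, replace $\sigma$ by $-\sigma$ and $F(m)$ by $F(-m)$. The estimates (21) hold equally around $-m_*$, so the proof is unchanged. $\square$

## References

1. K. S. Alexander, M. Biskup, L. Chayes, Colligative properties of solutions: I. Fixed concentrations, *J. Stat. Phys.* 119 (2005). arXiv:math-ph/0407034.
2. K. S. Alexander, M. Biskup, L. Chayes, Colligative properties of solutions: II. Vanishing concentrations, *J. Stat. Phys.* 119 (2005). arXiv:math-ph/0407035.
3. K. S. Alexander, On weak mixing in lattice models, *Probab. Theory Relat. Fields* 110 (1998).
4. M. Biskup, L. Chayes, R. Kotecký, On the formation/dissolution of equilibrium droplets, *Europhys. Lett.* 60 (2002).
5. M. Biskup, L. Chayes, R. Kotecký, Critical region for droplet formation in the two-dimensional Ising model, *Comm. Math. Phys.* 242 (2003).
6. T. Bodineau, The Wulff construction in three and more dimensions, *Comm. Math. Phys.* 207 (1999).
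7. T. Bodineau, Slab percolation for the Ising model, *Probab. Theory Relat. Fields* 132 (2005).
8. T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Relat. Fields* 135 (2006).
9. T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, *J. Math. Phys.* 41 (2000).
10. R. Cerf, *The Wulff Crystal in Ising and Percolation Models*, Lecture Notes in Math. 1878, Springer, 2006.
11. R. Cerf, Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).
12. O. Couronné, R. J. Messikh, Surface order large deviations for 2D FK-percolation and Potts models, *Stochastic Process. Appl.* 113 (2004).
13. J. N. Darroch, On the distribution of the number of successes in independent trials, *Ann. Math. Statist.* 35 (1964).
14. J.-D. Deuschel, Á. Pisztora, Surface order large deviations for high-density percolation, *Probab. Theory Relat. Fields* 104 (1996).
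15. R. Dobrushin, R. Kotecký, S. Shlosman, *Wulff Construction: A Global Shape from Local Interaction*, Amer. Math. Soc., 1992.
16. H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature, *Comm. Math. Phys.* 374 (2020). arXiv:1808.00439.
17. A. Figalli, F. Maggi, A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, *Invent. Math.* 182 (2010).
18. D. Ioffe, R. H. Schonmann, Dobrushin–Kotecký–Shlosman theorem up to the critical temperature, *Comm. Math. Phys.* 199 (1998).
19. Á. Pisztora, Surface order large deviations for Ising, Potts and percolation models, *Probab. Theory Relat. Fields* 104 (1996).
20. R. H. Schonmann, Second order large deviation estimates for ferromagnetic systems in the phase coexistence region, *Comm. Math. Phys.* 112 (1987).
21. Á. Timár, Boundary-connectivity via graph theory, *Proc. Amer. Math. Soc.* 141 (2013).
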